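# Ordered real forms of Zilber's fields, and exponential closedness up to roots of unity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Zilber field, of any cardinality, has an involution on whose fixed field exponentiation is increasing. The fixed field can be the real exponential field if and only if the real Schanuel conjecture holds. The geometric input is that Zilber's exponential-algebraic closedness conjecture holds up to roots of unity, for all rotund varieties. It follows that complex exponentiation modulo roots of unity is quasiminimal.

## 1. Introduction

Let $G=\mathbb G_a\times\mathbb G_m$, and write points of $G^n$ as $(z,w)$. An integer matrix $M$ with $n$ columns acts by $M(z,w)=(Mz,w^M)$. An irreducible variety $V\subseteq G^n$ is *rotund* if $\dim MV\ge \operatorname{rk}M$ for all $M$. It is *free* if neither $q\cdot z$ nor $w^q$ is constant on $V$ for any nonzero $q\in\mathbb Z^n$. Given an exponential map $E$, a *solution* of $V$ is a tuple $b$ with $(b,E(b))\in V$.

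A *Zilber field* is an algebraically closed field $K$ of characteristic zero with a surjective homomorphism $E:K\to K^\times$ such that:

- **(Z1)** $\ker E=\tau\mathbb Z$ with $\tau$ transcendental.
- **(Z2)** $\operatorname{td}(b,E(b))\ge \operatorname{ldim}_{\mathbb Q}(b)$ for every tuple $b$.
- **(Z3)** Every free rotund $V\subseteq G^n$ of dimension $n$ has a solution $b$ with $(b,E(b))$ generic over any given finite set.
- **(Z4)** The exponential-algebraic closure $\operatorname{ecl}$ of a finite set is countable.

A Zilber field is determined up to isomorphism by its $\operatorname{ecl}$-dimension ([Z], [BK, Theorem 9.1], and [K3] for countable fields). Zilber conjectured that the one of cardinality $2^{\aleph_0}$, denoted $\mathbb B$, is isomorphic to $\mathbb C_{\exp}$.

### The problem

Zilber's conjecture predicts an analogue of complex conjugation on $\mathbb B$. Kirby, Macintyre, Onshuus, Zilber and others asked whether $\mathbb B$ has an involution, and whether exponentiation can be increasing on its real closed fixed field. See [K3], [KMO] and the introduction of [M].

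The best previous result I know is Mantova's [M]. He constructed involutions on Zilber fields of cardinality at most $2^{\aleph_0}$, but with exponentiation discontinuous on the fixed field. He obtained increasing exponentials only after weakening (Z3). Shkop [Sh] constructed countable real closed subfields with increasing exponentials. We settle the question in every cardinality.

**Theorem A.** *Every Zilber field $(K,E)$ has an automorphism of order two, with fixed field $R$, such that $E$ restricts to an isomorphism of ordered groups $(R,+,<)\to(R^{>0},\cdot,<)$.*

**Theorem B.** *The following are equivalent.*

1. *Schanuel's conjecture holds for tuples of real numbers.*
2. *There is an exponential map $E$ on $\mathbb C$, commuting with complex conjugation, such that $(\mathbb C,E)\cong\mathbb B$ and $|E(z)|=|e^z|$ for all $z$.*

Zilber's exponential-algebraic closedness conjecture says that free rotund varieties have solutions in $\mathbb C_{\exp}$. It is known when the additive projection is dominant [BM] or is a curve [MM], and for products of a linear space with a subvariety of the torus [G]. For arbitrary rotund varieties, Kirby [K4] proved it up to multiplication by elements of any subgroup that is dense in $\mathbb C^\times$. We show that roots of unity suffice.

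**Theorem C.** *Let $V\subseteq G^n$ be a rotund complex variety of dimension $n$. The points $(z,w)\in V$ for which every $w_je^{-z_j}$ is a root of unity are Zariski dense in $V$.*

**Corollary D.** *Let $\Gamma=\{(z,w): we^{-z}\text{ is a root of unity}\}$. Then $(\mathbb C,+,\cdot,\Gamma)$ is quasiminimal: every definable subset of $\mathbb C$ is countable or co-countable.*

Kirby [K4] proved this for the coarser relation $we^{-z}\in\exp(\mathbb Q+2\pi i\mathbb Q)$. We do not prove the exact closedness conjecture or the quasiminimality of $\mathbb C_{\exp}$.

### Method

We start from the key idea of Kirby's note [K2]: under the Schanuel property, a solution is generic as soon as it is linearly independent over a suitable finite set. Kirby used this to show that (Z3) is first-order modulo the other axioms, and that Zilber fields are atomic over a basis.

We use it to replace (Z3) by tasks that stay accomplished in every extension. As in the construction of a prime model, we perform a task only when it is still unaccomplished. This gives (Z4) in every cardinality.

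The remaining difficulty is to perform each task without destroying monotonicity. This requires a global existence theorem for the equations $|w_j|=|e^{z_j}|$, which we prove topologically in Sections 2 and 3.

## 2. A vanishing theorem

Put $\omega_j=dz_j-dw_j/w_j$. Call a nonempty, smooth, affine, locally closed subvariety $U\subseteq G^n$ *framed* if $\omega_1,\dots,\omega_n$ form a basis of every cotangent space of $U$. The next lemma is a known consequence of Ax's theorem; compare [K4].

**Lemma 2.1.** *A rotund variety $V\subseteq G^n$ of dimension $n$, over an algebraically closed field $F$ of characteristic zero, has a framed open subset.*

*Proof.* Otherwise some nonzero $F$-derivation of $F(V)$ annihilates every $\omega_j$. Let $C$ be its field of constants. Let the rows of $M$ be a basis of $\{q\in\mathbb Z^n:q\cdot z\in C\}$, and put $k=\operatorname{rk}M$. Then $M(z,w)$ has coordinates in $C$, and $k<n$. By [A, Theorem 3], $\operatorname{td}(F(V)/C)\ge n-k+1$. Hence $\dim MV\le\operatorname{td}(C/F)<k$, a contradiction. ∎

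Over $\mathbb C$, define
$$\mu(z,w)=\operatorname{Re}z-\log|w|\in\mathbb R^n,$$
with the operations taken coordinatewise. Homology has complex coefficients unless a local system is displayed.

**Proposition 2.2.** *Let $U$ be framed and defined over a subfield $k_0\subseteq\mathbb C$. For $\xi\in\mathbb R^n\setminus\{0\}$ and $c\in\mathbb R$,*
$$H_i\big(U,\{\xi\cdot\mu<c\}\big)=0\qquad\text{for } i<\operatorname{td}(\xi/k_0).$$

We use Sabbah's comparison theorem [Sa, §1] in the following form. Let $f$ be a regular function on a smooth affine variety $U$. Let $\nabla$ be a flat connection on $\mathcal O_U$ with regular singularities, and let $L$ be its local system of horizontal sections. Then, for large $C$, the algebraic de Rham cohomology of $\nabla+df$ is isomorphic to $H^*(U,\{\operatorname{Re}f<-C\};L)$.

*Proof.* Put $r=\operatorname{td}(\xi/k_0)$, $f=\xi\cdot z$ and $A_C=\{\operatorname{Re}f<-C\}$. A regular function is a locally trivial fibration outside finitely many values. So for large $C$ the inclusions among the $A_C$ are homotopy equivalences. For $\lambda\in(\mathbb C^\times)^n$, let $L_\lambda$ be the pullback by $w$ of the rank-one local system with monodromies $\lambda_1,\dots,\lambda_n$.

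**Step 1: algebraic vanishing.** The vector fields $\partial_j$ dual to the closed forms $\omega_j$ commute. They make $k_0[U]$ a module over $P=k_0[T_1,\dots,T_n]$. The complex $(\Omega^\bullet(U),d+\xi\cdot\omega)$ is the Koszul complex of the operators $\partial_j+\xi_j$. Its $i$-th cohomology is therefore
$$\operatorname{Tor}^P_{n-i}(k_0[U],\mathbb C),$$
where $T_j$ acts on $\mathbb C$ as $-\xi_j$.

Let $\mathfrak p$ be the kernel of $P\to\mathbb C$. This Tor group can be computed over $P_{\mathfrak p}$, a regular local ring of dimension $n-r$. So it vanishes for $i<r$. Sabbah's theorem now gives
$$H^i(U,A_C;L_\lambda)=0\qquad(i<r,\ C\gg0)\tag{1}$$
for $\lambda=e^{2\pi i\xi}$.

**Step 2: rational directions.** Let $Q\subseteq\mathbb R^n$ be the smallest rational subspace containing $\xi$. The pair $(U,A_C)$ has finite homotopy type. So (1) is a Zariski open condition on $\lambda$ in the torus $\exp(Q\otimes\mathbb C)$, and it holds wherever some nonzero regular function $\Pi$ on this torus does not vanish.

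For $\eta$ outside finitely many hyperplanes of $Q$, the exponential sum $s\mapsto\Pi(e^{2\pi is\eta})$ is not identically zero. Thus, for a dense set of rational $\eta\in Q$, statement (1) holds with $\lambda=e^{2\pi is\eta}$ for some irrational $s$. Call these $\eta$ *good*.

**Step 3: moving to a good direction.** For $\eta\in Q$ put
$$\alpha_\eta=df-\sum_j\eta_j\,\frac{dw_j}{w_j},\qquad \varphi_\eta=\operatorname{Re}f-\eta\cdot\log|w|.$$
Here $f=\xi\cdot z$ stays fixed. We have $d\varphi_\eta=\operatorname{Re}\alpha_\eta$ and $\varphi_\xi=\xi\cdot\mu$.

Choose a smooth projective compactification $X$ of $U$, with simple normal crossings boundary $\partial X$, such that $f$ extends to a morphism $X\to\mathbb P^1$. A hermitian metric on $T_X(-\log\partial X)$ gives a complete metric on $U$ in which the forms $dw_j/w_j$ are bounded.

Let $\partial^*$ be the union of the boundary components along which $f$ has a pole or $\xi\cdot\operatorname{ord}(w)\neq0$. Along every other component, $\eta\cdot\operatorname{ord}(w)=0$ for all $\eta\in Q$, by the choice of $Q$. Hence $\alpha_\eta$ extends holomorphically, and $\varphi_\eta$ smoothly, to $X\setminus\partial^*$.

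For $\eta$ near $\xi$, the norm $|\alpha_\eta|$ is uniformly bounded away from zero on a fixed neighbourhood of $\partial^*$. Indeed, near a point where $f=\infty$, the norm $|df|$ is comparable to $|f|$. At any other point of $\partial^*$, the form $\alpha_\xi$ is logarithmic with a nonzero residue.

For such $\eta$, let $Z_\eta\subseteq X\setminus\partial^*$ be the zero set of $\alpha_\eta$ as a section of $\Omega^1_X(\log\partial X)$. It is a compact analytic set. Each of its irreducible components lies generically in one stratum of $(X,\partial X)$, so $\alpha_\eta$ restricts to zero on it. In particular, $\varphi_\eta(Z_\eta)$ is finite.

By taking direct limits in $c$, we may assume $c\notin\varphi_\xi(Z_\xi)$. By compactness there is $\varepsilon>0$ such that, for all $\eta$ near $\xi$,
$$|\varphi_\eta-c|\le\varepsilon\ \Longrightarrow\ |\alpha_\eta|\ge\varepsilon.\tag{2}$$

Join $\xi$ to a nearby good $\eta$ by a segment, and let $\varphi_t$ be the corresponding functions. Take a cutoff $\chi$ supported in $(-\varepsilon,\varepsilon)$ and equal to $1$ near $0$. The time-dependent vector field
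$$-\chi(\varphi_t-c)\,\dot\varphi_t\,\frac{\operatorname{grad}\varphi_t}{|\operatorname{grad}\varphi_t|^2}$$
grows at most linearly with distance, because $\log|w|$ is Lipschitz. So its flow exists along the whole segment, and it carries $\{\varphi_\xi<c\}$ onto $\{\varphi_\eta<c\}$. It remains to prove the vanishing for $\varphi_\eta$. Let $L$ be the local system supplied by Step 2 for this $\eta$.

**Step 4: changing the level and the coefficients.** Choose $m\ge1$ with $m\eta\in\mathbb Z^n$, and put
$$g=w^{m\eta},\qquad h=e^{mf}/g:U\to\mathbb C^\times.$$
Then $dh/h=m\alpha_\eta$ and $\log|h|=m\varphi_\eta$. The map $h$ extends to $X\setminus\partial^*$, and $\Sigma=h(Z_\eta)$ is finite.

Over each compact subset of $\mathbb C^\times\setminus\Sigma$, the norm $|\alpha_\eta|$ is bounded away from zero. By completeness, paths lift horizontally. So $h$ is a locally trivial fibration over $\mathbb C^\times\setminus\Sigma$.

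We now use the standard decomposition into vanishing homology groups, as in [Br]. Let $\rho>0$ differ from all $|b|$ with $b\in\Sigma$. Around each $b\in\Sigma$ with $|b|>\rho$, take a small closed disc $\Delta_b$. Join these discs to the circle $|t|=\rho$ by disjoint arcs, ending at points $b'\in\partial\Delta_b$. Then $\mathbb C^\times$ deformation retracts onto the union of the discs, the arcs and $\{0<|t|\le\rho\}$. Homotopy lifting and excision give
$$H_i(U,\{|h|<\rho\};L')\cong\bigoplus_{b\in\Sigma,\ |b|>\rho}H_i\big(h^{-1}(\Delta_b),h^{-1}(b')\big)\tag{3}$$
for every rank-one local system $L'$ pulled back by $h$. The summands do not depend on $\rho$ or $L'$.

Since $h$ is homotopic to $1/g$, both $L$ and its dual are pulled back by $h$. By (2), the value $\rho=e^{mc}$ is allowed in (3). For small $\rho$, all summands occur. It therefore suffices to prove
$$H^i(U,B_C;L)=0\qquad(i<r,\ C\gg0),\qquad B_C=\{\varphi_\eta<-C\}.\tag{4}$$
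For large $C$, the inclusions among the $B_C$ are also homotopy equivalences.

**Step 5: comparison at infinity.** We claim that the restriction maps
$$\varinjlim_C H^*(A_C;L)\longrightarrow\varinjlim_C H^*(A_C\cap B_C;L)\longleftarrow\varinjlim_C H^*(B_C;L)$$
are isomorphisms. Then (1) and the five lemma give (4).

Sheaf cohomology on the compact space $X$ commutes with direct limits. By the Leray spectral sequences of the three inclusions into $X$, the claim can be checked on stalks. That is, we intersect the three sets with a small polydisc $W$ about a point $x\in X$, and take the limit over $W$ and $C$. We use coordinates $y$ adapted to $\partial X$.

*Case (a): along some boundary component $\{y_1=0\}$ through $x$, the function $g$ has a zero or pole and $f$ has no pole.* The monodromy of $L$ around this component is nontrivial, because $s$ is irrational. By the Künneth formula, every open subset of $W\cap U$ that is invariant under rotation of $y_1$ has zero cohomology with coefficients in $L$.

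If $f(x)=\infty$, absorb a unit into a polar coordinate to make $f$ a monomial. Then absorb a unit into $y_1$ to make $g$ a monomial. All three sets are now rotation invariant.

If $f(x)\ne\infty$, make $g$ a monomial. For large $C$ the set $A_C\cap W$ is empty, and the systems $B_C\cap W$ and $\{|g|>C\}\cap W\cap U$ are mutually cofinal. In both situations all three limits vanish.

*Case (b): there is no such component.* If $f(x)\neq\infty$, then $g$ is a unit at $x$, and all three sets are empty for large $C$.

Otherwise make $f$ a monomial, with a pole along $\{y_1=0\}$. Then $\log|g|=O(\log|f|)$, and the derivative of $\log|g|$ with respect to $\arg y_1$ is bounded. Fix $C$ and take $W$ small. As $y_1$ rotates, $\theta=\arg f$ varies linearly, and
$$\varphi_\eta+C=|f|\,(\cos\theta+e(\theta))$$
with $e$ uniformly small in the $C^1$ norm. The same holds for $\operatorname{Re}f+C$. So each of the three sets meets each arc $0\le\theta\le2\pi$ in an interval that contains $\pi$ and omits the endpoints. Rotation therefore deformation retracts all three onto $\{f\in\mathbb R_{<0}\}\cap W\cap U$. This proves the claim. ∎

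## 3. Solving the equations in absolute value

In this section, "definable" refers to the o-minimal structure $\mathbb R_{\exp}$ [W]. We use triangulation, triviality and dimension theory from [D]. We also use the duality
$$H^j_c(Y)\cong H_{\dim N-j}(N,N\setminus Y)$$
for a closed subset $Y$ of an oriented manifold $N$.

**Theorem 3.1.** *Let $U$ be framed. Let $\nu:U\to\mathbb R^n$ be continuous and definable, with $\nu-\mu$ bounded. Then $\nu^{-1}(0)$ has real dimension at least $n$.*

*Proof.* Suppose $|\nu-\mu|\le C$. Let $k_0$ be a countable field of definition of $U$, let $S\subset\mathbb R^n$ be the unit sphere, and put
$$Y=\{(p,\xi)\in U\times S:\xi\cdot\mu(p)\ge-C\}.$$
Triangulate $S$ so that $Y$ is a product over each open simplex.

An open simplex $\sigma$ of dimension $d$ contains a point $\xi$ with $\operatorname{td}(\xi/k_0)\ge d$. For $t>0$ transcendental over $k_0(\xi)$, we have $\operatorname{td}(t\xi/k_0)\ge d+1$, since $|\xi|=1$. Proposition 2.2, applied to $t\xi$, gives
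$$H_c^{2n}(\sigma\times Y_\xi)\cong H_c^{2n-d}(Y_\xi)\cong H_d(U,U\setminus Y_\xi)=0.$$
Induction over the skeleta gives $H^{2n}_c(Y)=0$.

Suppose that $Z=\nu^{-1}(0)$ has dimension less than $n$. Then $\dim(Z\times S)\le2n-2$, so $H^{2n}_c(Y\setminus(Z\times S))=0$ as well. Put $U'=U\setminus Z$ and $O=(U'\times S)\setminus Y$. Duality gives $H_{n-1}(U'\times S,O)=0$. So some class $\gamma\in H_{n-1}(O)$ maps to $[\mathrm{pt}]\times[S]$. For $n=1$ we take $[S]=[1]-[-1]$.

On $O$ we have $\xi\cdot\nu(p)<0$. Hence the maps $O\to S$ given by $\xi$ and by $-\nu(p)/|\nu(p)|$ are homotopic. The first sends $\gamma$ to $[S]\ne0$. The second factors through $U'$, so it sends $\gamma$ to $0$. This is a contradiction. ∎

**Proof of Theorem C.** By Lemma 2.1, any nonempty Zariski open subset of $V$ contains a framed open set $U$. The map $(z,w)\mapsto we^{-z}$ is a local biholomorphism on $U$, so its image is open. By Theorem 3.1 with $\nu=\mu$, this image meets $(S^1)^n$. It therefore contains a torsion point. ∎

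**Proof of Corollary D.** In the terminology of [K4, §§3–4], the structure is a full $\Gamma$-field. It has the countable closure property, as does every blurring of $\mathbb C_{\exp}$ by a countable group [K4, §3]. Theorem C shows that it is $\Gamma$-closed. A full, $\Gamma$-closed $\Gamma$-field with the countable closure property is quasiminimal [BK, Corollary 11.7]. ∎

## 4. Points compatible with an ordering

Call an irreducible closed variety $V\subseteq G^n$ *simple* if $\dim V=n$ and $\dim MV>\operatorname{rk}M$ whenever $0<\operatorname{rk}M<n$. Simple varieties are rotund. They are also free, except for the curves $\{a\}\times\mathbb G_m$ and $\mathbb G_a\times\{a\}$.

Let $R$ be real closed and $F=R(i)$. Let $\Lambda\subseteq R$ be a $\mathbb Q$-subspace, and let $E:\Lambda\to R^{>0}$ be a strictly increasing homomorphism. For a real closed field $R'\supseteq R$, call $(z,w)\in G^n(R'(i))$ *compatible* if
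$$\operatorname{sign}(q\cdot\operatorname{Re}z-d)=\operatorname{sign}(|w|^q-E(d))\qquad\text{for all }q\in\mathbb Z^n,\ d\in\Lambda.$$

**Proposition 4.1.** *Every free simple $V\subseteq G^n$ over $F$ has a compatible point $p=(z,w)$, over some $R'(i)$, such that either*

1. *$\operatorname{Re}z\in\Lambda^n$ and $\operatorname{td}(p/F)=n$; or*
2. *$\operatorname{td}(p,\bar p/F)=2n$.*

*Proof.* Suppose that, for some $x\in\Lambda^n$, the points of $V(F)$ with $\operatorname{Re}z=x$ and $|w|=E(x)$ are Zariski dense. Then the compactness theorem gives (1). Assume from now on that there is no such $x$.

Fix finitely many pairs $(q_l,d_l)\in(\mathbb Z^n\setminus\{0\})\times\Lambda$, and put $e_l=E(d_l)$. We shall find a smooth point of $V(F)$ at which the corresponding signs agree and are all nonzero. They then agree on a set of real dimension $2n$, and compactness gives (2).

For a sign vector $s$, put
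$$P_s=\{x\in R^n:\operatorname{sign}(q_l\cdot x-d_l)=s_l\text{ for all }l\},$$
$$P'_s=\{r\in(R^{>0})^n:\operatorname{sign}(r^{q_l}-e_l)=s_l\text{ for all }l\}.$$
Let $k_s$ be the rank of $\{q_l:s_l=0\}$. Take a framed principal open set $U\subseteq V$, and put
$$U_s=\{(z,w)\in U(F):\operatorname{Re}z\in P_s,\ |w|\in P'_s\}.$$
After shrinking $U$, the following hold.

- **(a)** $P_s\neq\emptyset$ if and only if $P'_s\neq\emptyset$.
- **(b)** If $k_s>0$, then $\dim_R U_s<2n-k_s$.

Statement (a) follows from quantifier elimination for nontrivial divisible ordered abelian groups.

For (b), first let $k_s=n$. Then $U_s$ lies in one of the non-dense sets considered at the start, and we remove its Zariski closure.

If $0<k_s<n$, let $M$ be the matrix with rows $q_l$ for $s_l=0$. By simplicity, we can shrink $U$ so that the fibres of $M$ on $U$ have dimension less than $n-k_s$. For a point $p$ of $U_s$ over any real closed extension, $M\bar p$ is rational over $F(Mp)$. Hence
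$$\operatorname{td}(p,\bar p/F)\le n+\operatorname{td}(\bar p/F(M\bar p))<2n-k_s.\tag{5}$$
This proves (b).

It remains to show that, for any framed $U$ and any $d_l\in R$, $e_l\in R^{>0}$, conditions (a) and (b) imply that $U_s\ne\emptyset$ for some $s$ with $k_s=0$. For fixed $q_l$, and $U$ defined by equations and an inequation of bounded degree, this is a first-order statement about ordered fields. By Tarski's theorem we may assume $R=\mathbb R$.

Identify $P'_s$ with its image under $\log$, and consider only those $s$ with $P_s\ne\emptyset$. Both $P_s$ and $P'_s$ are relatively open polyhedra of dimension $n-k_s$. Their closures have the same recession cone, so they are at finite Hausdorff distance. Let $\pi_s$ be the nearest-point projection onto $\overline{P'_s}$. Choose a continuous semialgebraic partition of unity $(\lambda_s)$ with
$$\{\lambda_s>0\}=\{x:\operatorname{dist}(x,P_s)<1,\text{ and }\operatorname{sign}(q_l\cdot x-d_l)=s_l\text{ whenever }s_l\neq0\}.$$
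For $b=(b_s)\in B=\prod_sP'_s$, define
$$\Phi_b(x)=\sum_s\lambda_s(x)\left(\pi_s(x)+\frac{b_s-\pi_s(x)}{1+|\pi_s(x)|}\right).$$
For each $b$, the difference $\Phi_b(x)-x$ is bounded.

Suppose $x\in P_s$. Every $t$ with $\lambda_t(x)>0$ satisfies $P'_t\subseteq\overline{P'_s}$. So $\Phi_b(x)$ is a convex combination of points of $\overline{P'_s}$ in which $b_s$ has positive weight. Therefore $\Phi_b(x)\in P'_s$.

Apply Theorem 3.1 to $\nu_b=\Phi_b(\operatorname{Re}z)-\log|w|$. It shows that $I=\{(p,b):\nu_b(p)=0\}$ has dimension at least $n+\dim B$. If $(p,b)\in I$, then $p$ lies in some $U_s$, and $b_s$ is determined by $p$ and the other $b_t$. Thus, for some $s$,
$$n+\dim B\le\dim U_s+\dim B-(n-k_s).$$
This says $\dim U_s\ge2n-k_s$, and (b) forces $k_s=0$. ∎

## 5. Proof of Theorem A

### Predimension

Let $D$ be a $\mathbb Q$-subspace of an algebraically closed field $F$, and let $E:D\to F^\times$ be a homomorphism. Write $\langle b\rangle$ for the $\mathbb Q$-span of a tuple $b$. For a subspace $A\subseteq D$, let $F_A$ be the algebraic closure of $\mathbb Q(A,E(A))$. When $B$ is finite-dimensional over $A$, put
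$$\delta(B/A)=\operatorname{td}(F_{A+B}/F_A)-\dim_{\mathbb Q}((A+B)/A).$$
This function is additive in towers, and $\delta(B/A)\le\delta(B/A\cap B)$.

Call $A$ *strong* if $\delta(B/A)\ge0$ for all such $B$. Strongness is transitive and passes to unions of chains. Axiom (Z2) says that $0$ is strong.

We use Zilber's description of $\operatorname{ecl}$ under (Z2); see [Z] and [K1, Theorem 1.3]. The $\operatorname{ecl}$-dimension of a finite set $S$ is the minimum of $\delta(B/0)$ over finite-dimensional $B\supseteq S$. The subspaces attaining this minimum are strong, and $\operatorname{ecl}(S)$ is their directed union.

The following lemma is the idea from [K2, §2.3].

**Lemma 5.1.** *Let $A$ be strong, and let $V\subseteq G^n$ be irreducible of dimension $n$ over $F_A$. If a solution $b$ of $V$ is linearly independent over $A$, then $(b,E(b))$ is generic in $V$ over $F_A$, and $A+\langle b\rangle$ is strong.*

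*Proof.* We have $0\le\delta(\langle b\rangle/A)=\operatorname{td}(b,E(b)/F_A)-n\le0$. Equality gives genericity, and additivity gives strongness. ∎

### Stages and steps

A *stage* is a triple $(F,D,E)$ as above such that:

- $F=F_D=R(i)$ with $R$ real closed;
- $D$ is stable under conjugation, and $E$ commutes with conjugation;
- $E$ is strictly increasing on $D\cap R$;
- (Z1) holds.

Extensions of stages are required to preserve conjugation and the kernel. An extension $D\subset D'$ is a *generic step* if $D'=D+\mathbb Qt$, where $t$ is real and $t,E(t)$ are algebraically independent over $F$.

It is a *solution step* if $D'=D+\langle b,\bar b\rangle$, where $b$ is an $n$-tuple linearly independent over $D$, the locus $V$ of $p=(b,E(b))$ over $F$ is simple, and either

1. $D'=D+\langle b\rangle$; or
2. $V$ is free and $\operatorname{td}(p,\bar p/F)=2n$.

In every step $D$ is strong in $D'$. In a solution step, $\delta(D'/D)=0$. The next lemma is related to Mantova's analysis of restrictions of scalars in [M].

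**Lemma 5.2.** *In a solution step, let $D\subsetneq B\subseteq D'$ be a conjugation-stable subspace with $\delta(B/D)=0$. Then $B=D'$.*

*Proof.* In case 1 this is the simplicity of $V$. In case 2, put $B_1=D+\langle b\rangle$ and $B_2=\overline{B_1}$, the conjugate subspace. The subspaces of predimension zero over $D$ are closed under sums and intersections.

Suppose $B\ne D'$. Simplicity and conjugation-stability give $B\cap B_1=B\cap B_2=D$. Simplicity of $\bar V$, applied over $B_1$, gives $B+B_1=D'$. Thus $B$ is spanned over $D$ by $Mb+m\bar b$, for some nonsingular integer matrix $M$ and some $m\ge1$. It follows that $\dim(MV+m\bar V)=n$.

All translates of the closure of $MV$ by points of $m\bar V$ therefore coincide. So this closure has an $n$-dimensional stabilizer, and is a coset of a connected subgroup $H_a\times H_m\subseteq\mathbb G_a^n\times\mathbb G_m^n$. Multiplicative freeness forces $H_m=\mathbb G_m^n$. Then $H_a=0$, contradicting additive freeness. ∎

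There are two kinds of *task* over a stage.

- **(T1)** Given a free simple $V$ over $F$ and a finite set $S\subset F$, find a solution of $V$ that is linearly independent over $S$.
- **(T2)** Given $V=\{a\}\times\mathbb G_m$ with $a\in R\cup iR$, or $V=\mathbb G_a\times\{a\}$ with $a>0$ or $|a|=1$, find a solution of $V$.

An accomplished task stays accomplished in every extension.

**Lemma 5.3.** *Every unaccomplished task can be accomplished by a solution step whose variety is $V$.*

*Proof.* For (T1), take $p=(z,w)$ from Proposition 4.1, with $\Lambda=D\cap R$.

For (T2), choose the nonconstant coordinate of $p$ transcendental over $F$, as follows. If the fixed coordinate is an imaginary $z$ or a $w$ of modulus one, arrange that $z$ is imaginary and $|w|=1$. Otherwise arrange that $z$ is real, $w$ is positive, and they realize corresponding cuts over $\Lambda$ and $E(\Lambda)$. In each case $p$ is compatible.

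Write $z=x+iy$. As in [M], adjoin to $D$ those $x_j$ and $iy_j$ that are not already in it. Let $E(x_j/m)$ be the positive $m$-th root of $|w_j|$. Let $(E(iy_j/m))_m$ be any coherent system of roots of $w_j/|w_j|$.

The new generators are linearly independent over $D$, and their images are multiplicatively independent over $E(D)$. For (T1) this follows from the freeness of $V$, or of $V\times\bar V$. For (T2) it holds because the task was unaccomplished, and $E(D)$ is divisible and contains all roots of unity.

So $E$ is well defined and has the same kernel. It commutes with conjugation, and compatibility says that it is increasing on real elements. Taking the algebraic closure of $F(p,\bar p)$ completes the step, with $b=z$. ∎

### Verifying the axioms

A *tower* is a continuous well-ordered chain of stages $(F_\beta,D_\beta,E)$ that starts with $D_0=\mathbb Q\tau$ and proceeds by generic steps and solution steps. Write $b_\beta$ and $V_\beta$ for the data of a solution step.

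Let $K$ be the union of a tower, and suppose that every task over $K$ is accomplished. By (T2), $E$ is total and surjective. Axioms (Z1) and (Z2) hold, since each step is strong and preserves the kernel.

**Lemma 5.4.** *$K$ satisfies (Z3).*

*Proof.* Let $V\subseteq G^n$ be free and rotund of dimension $n$. Take a finite-dimensional strong $A$ containing the given finite set and parameters for $V$. Let $p$ be generic in $V$ over $F_A$, in a large algebraically closed field containing $K$.

Call the row space of $M$ *tight* if $\dim MV=\operatorname{rk}M$. Choose a maximal chain of tight subspaces of $\mathbb Q^n$. After a change of coordinates in $\mathrm{GL}_n(\mathbb Z)$, it divides the coordinates into consecutive blocks.

Suppose inductively that the first few blocks of $p$ have the form $(c,E(c))$, with $c$ in $K$ and $A'=A+\langle c\rangle$ strong. By rotundity and the maximality of the chain, the locus $W$ of the next block over $F_{A'}$ is simple.

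The variety $W$ has a solution $c'$ linearly independent over $A'$. If $W$ is free, this is (T1). Otherwise any solution works, because $c'\in A'$ would contradict the freeness of $V$.

By Lemma 5.1, $(c',E(c'))$ is generic in $W$ over $F_{A'}$, and $A'+\langle c'\rangle$ is strong. Move $p$ by a field automorphism over $F_{A'}$ so that its next block is $(c',E(c'))$, and continue. ∎

**Lemma 5.5.** *Suppose that $K$ fails (Z4). Then there are a variety $X$, an uncountable set $I$ of solution steps, and tuples $c_\beta\equiv b_\beta \pmod{D_\beta}$ for $\beta\in I$, such that:*

1. *$X$ is the locus of $(c_\beta,E(c_\beta))$ over $F_\beta$, and $c_\beta$ is real if $b_\beta$ is.*
2. *If $\beta\in I$ has infinitely many predecessors in $I$, then every task with variety $V_\beta$ is already accomplished at stage $\beta$.*

*Proof.* Choose a finite conjugation-stable set $S$ with $C=\operatorname{ecl}(S)$ uncountable. Then $C$ is conjugation-stable. For any subspace $B$, write $B_\beta=B\cap D_\beta$. We have
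$$\delta(B_{\beta+1}/B_\beta)\ge\delta(B_{\beta+1}/D_\beta)\ge0.\tag{6}$$
If $B$ is finite-dimensional, the left sides sum to $\delta(B/0)$.

Now $C$ is a directed union of finite-dimensional subspaces $B$ with $\delta(B/0)\le|S|$. For each $\beta$, all sufficiently large such $B$ satisfy $\delta(B_{\beta+1}/B_\beta)\ge\delta(C_{\beta+1}/C_\beta)$. Hence $\delta(C_{\beta+1}/C_\beta)=0$ for all but finitely many $\beta$.

Consider such a $\beta$ with $C_{\beta+1}\neq C_\beta$. Equality holds throughout (6) for $B=C$. This has two consequences.

- The field $F_{C_{\beta+1}}$ is algebraically independent from $F_\beta$ over $F_{C_\beta}$.
- The step is a solution step, and $D_{\beta+1}=D_\beta+C_{\beta+1}$ by Lemma 5.2.

So we can choose $c_\beta\equiv b_\beta\pmod{D_\beta}$ in $C_{\beta+1}$, taking real parts if $b_\beta$ is real. The locus $X_\beta$ of $(c_\beta,E(c_\beta))$ over $F_\beta$ is then defined over $F_{C_\beta}$.

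Enumerate the first $\omega_1$ indices at which $C_\beta$ grows. The corresponding fields $F_{C_\beta}$ form a continuous chain of countable fields. At each limit position, $X_\beta$ is defined over an earlier field of the chain. By Fodor's lemma, uncountably many $X_\beta$ are defined over one countable field. So uncountably many equal a single $X$. This proves (1).

For (2), put $d=b_\beta-c_\beta\in D_\beta^n$. Then $V_\beta=X+(d,E(d))$. So for each $\gamma<\beta$ in $I$, the tuple $c_\gamma+d$ is a solution of $V_\beta$ in $D_\beta$. The tuples $c_\gamma$ are jointly linearly independent. Hence all but finitely many of these solutions are linearly independent over any given finite set. ∎

### The construction

Fix a cardinal $\kappa\ge0$. Start with $D_0=2\pi i\mathbb Q$ and the usual exponential map. Make $\kappa$ generic steps, choosing $t>R$ and $E(t)>R(t)$ each time.

Next, run through all tasks over the resulting stage. Apply Lemma 5.3 to a task only if it is still unaccomplished when its turn comes. Repeat this process $\omega$ times, and let $K$ be the union.

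Every task over $K$ is accomplished, so (Z1)–(Z3) hold. Axiom (Z4) holds because Lemma 5.5(2) would contradict the rule of the construction.

Any finitely many of the elements $t$ span, together with $\tau$, a strong subspace whose predimension is their number. So the elements $t$ are $\operatorname{ecl}$-independent. All later steps have predimension zero, so they form an $\operatorname{ecl}$-basis. Thus $K$ is the Zilber field of dimension $\kappa$.

Conjugation is an involution of $K$, and $E$ is increasing on its fixed field $R$. Finally, $E(\operatorname{Re}z)=|E(z)|$ shows that $E(R)=R^{>0}$. ∎

## 6. Proof of Theorem B

If (2) holds, then $E(x)=e^x$ for real $x$, and (Z2) gives (1). Now assume (1).

Write $\operatorname{dcl}$ for definable closure in $\mathbb R_{\exp}$, and $\dim(\,\cdot\,/\,\cdot\,)$ for the associated dimension. Definable closure agrees with real exponential-algebraic closure [JW, Theorem 4.2]. So [K1, Theorem 1.2] gives, for $N=\operatorname{dcl}(N)$ and every real tuple $u$,
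$$\operatorname{td}(u,e^u/N)-\operatorname{ldim}(u/N)\ge\dim(u/N).\tag{7}$$

We use stages inside $\mathbb C$ of cardinality less than $2^{\aleph_0}$, with the usual conjugation and with $E=\exp$ on $D\cap\mathbb R$. To compute $\delta$, extend $E$ to $D+\mathbb R$ by the real exponential. Call $D$ *admissible* if $\delta(\langle u\rangle/D)\ge0$ for all real tuples $u$.

If $D$ is admissible, then for all real tuples $u$ and $t$,
$$\operatorname{td}(u,e^u,t/F)-\operatorname{ldim}(u/D)\ge\dim(u,t/R).\tag{8}$$
Indeed, moving $t$ into $u$ does not increase the left side, so we may assume $t$ is empty. Put $N=\operatorname{dcl}(R)$ and $U_0=\langle u\rangle\cap N$. The left side equals $\delta(U_0/D)+\delta(\langle u\rangle/D+U_0)$. The first term is nonnegative, and the second is at least $\dim(u/N)$ by (7).

Inequality (8) gives a criterion for preserving admissibility:

> (∗) Let $D$ be admissible and $D'=D+\langle x,iy\rangle$, where $x,y$ are real and $y$ has length $l$. Suppose $\delta(D'/D)=0$. If $t=(y,\operatorname{Re}E(iy),\operatorname{Im}E(iy))$ satisfies $\dim(x,t/R)\ge l$, then $D'$ is admissible.

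To see this, note that for real $u$,
$$\delta(\langle u\rangle/D')\ge\operatorname{td}(u,x,e^u,e^x,t/F)-\operatorname{ldim}(u,x/D)-l\ge0.$$

Both (8) and (∗) also apply to $D=0$, which is admissible by hypothesis (1). Choose $y\notin\operatorname{dcl}(\emptyset)$, and set $\tau=iy$ and $E(q\tau)=e^{2\pi iq}$ for $q\in\mathbb Q$. By (∗), $D_0=\mathbb Q\tau$ is an admissible stage. We extend admissible stages in three ways.

**Adding a real number $a\notin D$.** Minimize $\delta(\langle u\rangle/D)$ over real tuples $u$ containing $a$. The minimum is $0$ or $1$. If it is $1$, adjoining $a$ is a generic step. If it is $0$, split $D\subset D+\langle u\rangle$ into minimal extensions of predimension zero. These are solution steps with real $b$, which we call *real steps*. Additivity of $\delta$ shows that admissibility is preserved. This operation covers the tasks (T2) concerning real arguments and positive values.

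**The other tasks (T2).** Follow Lemma 5.3, choosing $p$ in $G(\mathbb C)$ with $\dim(p/R)=1$. This is possible because $|\operatorname{dcl}(R)|<2^{\aleph_0}$. Criterion (∗) applies.

**Tasks (T1).** Take a framed open set $U\subseteq V$ defined over $F$. By Theorem 3.1, and since $|R|<2^{\aleph_0}$, there is $p=(z,w)\in U$ with $\mu(p)=0$ and $\dim(p/R)=n$.

In the local holomorphic coordinates $z-\log w$, the set $\{\mu=0\}$ is $i\mathbb R^n$. So every proper subvariety of $V$ meets it in dimension less than $n$. Hence $p$ is generic in $V$ over $F$.

Put $x=\operatorname{Re}z$, and let $k$ be the rank of $\{q\in\mathbb Z^n:q\cdot x\in D\}$. Apply (8) with $u=x$ and with $t$ the real coordinates of $p$. This gives $\operatorname{td}(p,\bar p/F)\ge2n-k$. The computation (5) excludes $0<k<n$. So $p$ is a compatible point satisfying one of the two alternatives of Proposition 4.1. The proof of Lemma 5.3 gives a solution step with $E(x)=|w|=e^x$, and (∗) applies.

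Now enumerate all real numbers and all tasks over $\mathbb C$ in a sequence of length $2^{\aleph_0}$. Add each real number when its turn comes. At a task, first add the real and imaginary parts of its parameters, and then perform it if it is still unaccomplished. Each item needs only finitely many steps, so every intermediate stage has cardinality less than $2^{\aleph_0}$.

The union is an exponential map $E$ on $\mathbb C$ that satisfies (Z1)–(Z3), commutes with conjugation, and has $|E(z)|=|e^z|$.

Suppose that (Z4) fails, and take $X$ and $I$ from Lemma 5.5. By part (2) of that lemma, uncountably many steps in $I$ are real steps. Their tuples $c_\beta$ are distinct real solutions of $X$ for the usual exponential. The points $(c_\beta,e^{c_\beta})$ are generic in $X$, so they all lie in one framed open subset. On a framed variety, the points with $w=e^z$ are isolated, and hence countable. This contradiction proves (Z4), so $(\mathbb C,E)\cong\mathbb B$. ∎

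**Remark.** Under the full Schanuel conjecture, $2\pi i\mathbb Q$ is admissible, so we can also arrange $\ker E=2\pi i\mathbb Z$. Obtaining the fixed field $\mathbb R$ in Theorem A unconditionally would require new transcendence results. In that case $E(x)=e^{\lambda x}$ on $\mathbb R$, and (Z2) would give $\operatorname{td}(u,e^u)\ge n-1$ for all $\mathbb Q$-linearly independent $u\in\mathbb R^n$.
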